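\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\np}{\medskip\noindent}
\newcommand{\point}{\medskip\refstepcounter{subsection}\noindent{\bf \thesubsection.} }
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Spec}{Spec}

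\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\pagestyle{plain}
\title{On Kostant root systems and differential operators on horospherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a parabolic subgroup of a complex reductive group $G$. We prove that the ring of differential operators on $G/[P,P]$ depends only on the Levi factor of $P$. The isomorphisms generalize the Gelfand--Graev action, and their effect on symbols is given by a product over Kostant roots. We deduce that the ring is simple, finitely generated and Noetherian, and we extend the gluing theorem of Bezrukavnikov, Braverman and Positselskii from Borel subgroups to all parabolic subgroups. Finite generation and the Noetherian property hold for every normal affine horospherical variety, while simplicity does not.
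\end{abstract}

\maketitle

\section{Introduction}

\point {\bf Background.}
Let $G$ be a simply connected semisimple complex group with Borel subgroup $B$. The ring $D(G/[B,B])$ of algebraic differential operators on the basic affine space is well understood. Gelfand and Graev found an action of the Weyl group $W$ on it by partial Fourier transforms. Using this action, Bezrukavnikov, Braverman and Positselskii, \cite{BBP}, proved that the ring is Noetherian and that its category of modules is glued, in the sense of \cite{KL}, from $|W|$ copies of the category of $\cD$-modules on $G/[B,B]$. The ring is simple and finitely generated, see Levasseur and Stafford, \cite{LS2}. Its associated graded ring is the ring of functions on the cotangent bundle, and $W$ acts on the latter as well, see \cite{GR} and \cite{GK}.

\np
In \cite{BK} Braverman and Kazhdan constructed, over a local field, normalized intertwining operators between $L^2(G/[P,P])$ and $L^2(G/[Q,Q])$ for any two parabolic subgroups with a common Levi factor. This leads to the problem of extending the algebraic theory to parabolic subgroups. Are $D(G/[P,P])$ and $D(G/[Q,Q])$ isomorphic? Are they finitely generated, Noetherian and simple? Does the gluing theorem hold? The construction of Gelfand and Graev does not carry over, because the planes along which they take Fourier transforms are replaced by cones over generalized Grassmannians, which are usually singular.

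\np
Several partial results are known. For some of these cones the ring of differential operators has been described by means of minimal representations or classical invariant theory, \cite{LSS}, \cite{LS1}; Hsu, \cite{Hs}, approaches maximal parabolic subgroups through harmonic analysis. Levasseur and Stafford, \cite{LS2}, showed under mild hypotheses that the coordinate ring of a highest weight variety is a simple module over its ring of differential operators. At the level of symbols, Fu and Liu, \cite{FL}, proved that the ring $\CC[T^*(G/[P,P])]$ is finitely generated and defines a symplectic variety. Most recently Grantcharov and Slipper, \cite{GS}, used quiver varieties to construct isomorphisms between these commutative rings in type A.

\np
In this paper we answer all of the questions above affirmatively, for every reductive group and every parabolic subgroup.

\point {\bf Horospherical spaces and Kostant roots.}
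Let $G$ be a connected reductive group. Fix a maximal torus with Lie algebra $\fh$, and a nondegenerate invariant form on $\fg$ which is rational and positive definite on the character lattice. We use the form to identify $\fg^*$ with $\fg$ and $\fh^*$ with $\fh$. Let $\Lambda$ be a subgroup of the character lattice. The toral subalgebra $\ft := \Lambda \otimes \CC \subset \fh$ determines a decomposition
\[
\fg = \fm \oplus \big(\oplus_{\nu \in R}\, \fg_\nu\big),
\]
where $\fm$ is the Lie algebra of the centralizer $M$ of $\ft$ and $R \subset \ft^* \setminus \{0\}$ is the {\it Kostant root system}, \cite{Ko}, \cite{DF}. A root $\nu \in R$ is {\it primitive} if it is a shortest element of $R \cap \RR\nu$. The {\it walls} $\ker \nu$ cut $\ft_\RR := \Lambda \otimes \RR$ into chambers. Each chamber gives a positive system $R_P \subset R$ and a parabolic subgroup $P = MN_P$ with $\fn_P = \oplus_{\nu \in R_P}\, \fg_\nu$. Let $\cP$ be the set of these subgroups. An element of $\ft_\RR$ is {\it $P$-dominant} if it lies in the closure of the chamber of $P$.

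\begin{definition}
The elements of $\Lambda$ extend to characters of every $P \in \cP$. Let $H_P \subset P$ be the intersection of their kernels and put $X_P := G/H_P$.
\end{definition}

\np
The spaces $X_P$ are exactly the quasi-affine horospherical homogeneous spaces of $G$, see \cite{Ti}. When $\Lambda$ is the whole character group of a Levi subgroup $M$, we have $\ft = \fz(\fm)$, the set $\cP$ consists of all parabolic subgroups with Levi factor $M$, and $X_P = G/[P,P]$.

\np
The group $M_0 := M \cap H_P$ and the torus $T := M/M_0 = P/H_P$ do not depend on $P$. The torus acts on $X_P$ from the right, so functions and differential operators are graded by $\Lambda$. A function has {\it weight} $\gamma$ if $f(xt) = \gamma(t) f(x)$. Let $\ft^\reg \subset \ft$ be the complement of the walls. We will see that all the cotangent bundles $T^*X_P$ contain the same dense open set
\[
\cU := G/M_0 \times \ft^\reg .
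\]
Thus the principal symbol $\sigma(d)$ of an operator $d$ on any $X_P$ is a function on $\cU$.

\begin{definition} \label{def-h}
For a primitive root $\nu$ set $\fn_\nu := \oplus_{k > 0}\, \fg_{k\nu}$, $\fp_\nu := \fm \oplus \fn_\nu$ and $\fl_\nu := \fn_{-\nu} \oplus \fp_\nu$. Let $P_\nu \subset L_\nu$ be the corresponding connected groups. Choose $e_\nu$ in the dense $P_\nu$-orbit of $\fn_\nu$, and let $h_\nu$ be the semisimple element of an $\mathfrak{sl}_2$-triple in $\fl_\nu$ with $[h_\nu, e_\nu] = 2e_\nu$.
\end{definition}

\np
By Lemma \ref{lem-h} below, $h_\nu \in \fp_\nu$, and the value $\gamma(h_\nu)$ of a character $\gamma \in \Lambda$ is an integer independent of the choices. When $\ft = \fh$, it is the value of $\gamma$ on the coroot of $\nu$. For each pair $\pm\nu$ of primitive roots choose an equation $\ell_\nu = \ell_{-\nu} \in \{\pm\nu\}$ of the wall. For $P, Q \in \cP$ define a rational function on $\ft$ by
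\begin{equation} \label{eq-c}
c_{Q,P}(\gamma) := \prod_{\nu \in R_P \setminus R_Q, \ \nu \text{ primitive}} \ell_\nu^{\,\gamma(h_\nu)} .
\end{equation}

\point {\bf Main results.}
The first theorem holds for an arbitrary $\Lambda$.

\begin{theorem} \label{main1}
Let $P \in \cP$.
\begin{enumerate}
\item[(i)] $\gr D(X_P) = \CC[T^*X_P]$.
\item[(ii)] Let $Z$ be $X_P$ or a normal affine $G$-variety with dense orbit $X_P$. Then the algebra $\gr D(Z)$ is finitely generated. Hence $D(Z)$ is finitely generated and left and right Noetherian.
\end{enumerate}
\end{theorem}

\np
Part (ii) covers all normal affine horospherical varieties. For toric varieties it is a theorem of Musson, \cite{Mu}.

\np
In the other two theorems $\ft = \fz(\fm)$. The half-sum $\rho_P$ of the $\fh$-roots of $\fn_P$ then lies in $\ft$. We embed $\CC[\ft]$ in $D(X_P)$ by letting $s$ act on local functions of weight $\gamma$ by the scalar $s(\gamma + \rho_P)$.

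\begin{theorem} \label{main2}
Assume that $\ft = \fz(\fm)$. For $P, Q \in \cP$ there is a unique isomorphism of algebras $F_{Q,P} : D(X_P) \to D(X_Q)$ such that
\begin{enumerate}
\item[(i)] $F_{Q,P}$ commutes with the homomorphisms from $U(\fg)$ and from $\CC[\ft]$;
\item[(ii)] $\sigma(F_{Q,P}(d)) = c_{Q,P}(\gamma)\, \sigma(d)$ for every operator $d$ of weight $\gamma$.
\end{enumerate}
Condition {\rm (i)} alone determines $F_{Q,P}$ up to the action of $T$. We have $F_{Q',Q} F_{Q,P} = F_{Q',P}$, and the formula in {\rm (ii)} defines an isomorphism of Poisson algebras $\CC[T^*X_P] \to \CC[T^*X_Q]$.
\end{theorem}

\np
We may therefore identify all the rings $D(X_P)$ with a single ring $D$. For each $P$ the localization functor $\Loc_P := \cD_{X_P} \otimes_D (\cdot)$ is left adjoint to the functor $\Gamma_P$ of global sections. The functors $\Loc_P \Gamma_Q$ form a comonad on the product, over $\cP$, of the categories of $\cD_{X_P}$-modules. As in \cite{BBP}, the {\it glued category} is the category of coalgebras over this comonad.

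\begin{theorem} \label{main3}
Assume that $\ft = \fz(\fm)$. Then
\begin{enumerate}
\item[(i)] the ring $D$ is simple;
\item[(ii)] the functor $(\Loc_P)_{P \in \cP}$ is exact and faithful, and it induces an equivalence between the category of $D$-modules and the glued category.
\end{enumerate}
\end{theorem}

\np
Simplicity may fail when $\ft \neq \fz(\fm)$, see Remark \ref{rem-segre}.

\point {\bf Approach.}
We take from Kostant, \cite{Ko}, and from Dimitrov and Fioresi, \cite{DF}, the idea of working with $R$ as with an ordinary root system: one varies the positive system and isolates one primitive root at a time. Here the subalgebra $\fl_\nu$ takes the place of a root $\mathfrak{sl}_2$. Reduction to $\fl_\nu$ proves the commutative version of Theorem \ref{main2}. Varying the positive system allows us to study each weight in a chamber where it is dominant.

\np
No Fourier transform is available in $\fl_\nu$, so we construct $F_{Q,P}$ in another way. The rings $D(X_P)$ are easily compared after inverting the nonzero elements of $\CC[\ft]$. We then show that the valuations defined by the primes of $\CC[\ft]$ force the weight spaces themselves to agree, up to one rational factor for each weight.

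\np
Some of the ingredients have close relatives in the literature. The birational maps of Section \ref{sec-cot} lift the flops studied by Namikawa, \cite{Na}. In weight zero, independence of $P$ is related to results of Borho and Jantzen on induced ideals, \cite{BJ}; quantizations of different symplectic resolutions and their bimodules are compared in \cite{BPW}. Our use of the Casimir element comes from Beilinson and Bernstein, \cite{BB}, and the inequality in Lemma \ref{lem-b} is familiar from Vogan's work on the weakly fair range, \cite{Vo}. The deduction of Theorem \ref{main3} from that lemma follows the strategy used for Borel subgroups in \cite{BBP} and \cite{LS2}.

\point {\bf Structure and contents.}
Section \ref{sec-cot} compares the rings $\CC[T^*X_P]$. Section \ref{sec-tw} collects facts on twisted differential operators, and Section \ref{sec-gen} compares these operators at a generic parameter. Theorems \ref{main1} and \ref{main2} are proved in Section \ref{sec-iso}, and Theorem \ref{main3} in Section \ref{sec-glue}. As an application, in Section \ref{sec-hw} we find the least order of an operator of given negative degree on a highest weight variety.

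\point {\bf Notation and conventions.}
\begin{itemize}
\item[-] Varieties and groups are complex, and $\cD$-modules are quasi-coherent left modules.
\item[-] Rings of differential operators are filtered by order.
\item[-] We fix positive roots for $\fm$, with half-sum $\rho_\fm$. Together with the roots of $\fn_P$ they form a positive system for $\fg$, with half-sum $\rho = \rho_\fm + \rho_P$.
\item[-] We write $|\lambda|^2$ for $(\lambda, \lambda)$, also when $\lambda$ is complex. The Casimir element is $\Omega \in U(\fg)$.
\item[-] The space $\CC[X_P]_\gamma$ of regular functions of weight $\gamma$ is a simple $G$-module if $\gamma$ is $P$-dominant, and is zero otherwise.
\end{itemize}

\section{Cotangent bundles} \label{sec-cot}

\np
The orthogonal complement of $\Lie H_P$ is $\ft + \fn_P$. Hence $T^*X_P = G \times_{H_P} (\ft + \fn_P)$. The torus $T$ acts freely by $[g,x]\,p = [gp, \Ad(p)^{-1}x]$, with quotient $Y_P := G \times_P (\ft + \fn_P)$. Let $\cL_\gamma$ be the line bundle on $Y_P$ whose sections are the functions of weight $\gamma$. Then
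\[
\CC[T^*X_P] = \oplus_{\gamma \in \Lambda}\, C^P_\gamma, \qquad C^P_\gamma := H^0(Y_P, \cL_\gamma).
\]
The morphism $\mu : Y_P \to \fg \times \ft$ sending $[g, z+n]$ to $(\Ad(g)(z+n), z)$ is projective. An irreducible polynomial $\pi \in \CC[\ft]$ defines a reduced irreducible divisor in $T^*X_P$. We denote the order of vanishing along it by $w^P_\pi$.

\begin{lemma} \label{lem-h}
The element $h_\nu$ lies in $\fp_\nu$. For $\gamma \in \Lambda$ the number $\gamma(h_\nu)$ is an integer which does not depend on the choices in Definition \ref{def-h}, and $\gamma(h_{-\nu}) = -\gamma(h_\nu)$.
\end{lemma}

\begin{proof}
By Richardson's theorem, \cite[Chapter 7]{CM}, the dense orbit exists, $[\fp_\nu, e_\nu] = \fn_\nu$, and the centralizer of $e_\nu$ in $\fl_\nu$ has dimension $\dim \fm$ and lies in $\fp_\nu$. Choose $h' \in \fp_\nu$ with $[h', e_\nu] = 2e_\nu$. Then $h_\nu - h'$ centralizes $e_\nu$, so $h_\nu \in \fp_\nu$. Two choices of $h_\nu$ for the same $e_\nu$ are conjugate under the connected centralizer of $e_\nu$, \cite[Chapter 3]{CM}. Thus all choices are conjugate under $P_\nu$, and $\gamma(h_\nu)$ is well defined. It is an integer because $h_\nu$ integrates to a cocharacter of $P_\nu$. The last assertion follows by applying a Chevalley involution, which exchanges $P_\nu$ with $P_{-\nu}$ and $\gamma$ with $-\gamma$.
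\end{proof}

\begin{lemma} \label{lem-open}
Let $L$ be $M$ or one of the groups $L_\nu$. Let $\ft^\circ$ be the set of elements of $\ft$ whose centralizer in $\fg$ is contained in $\fl$. Then the natural map
\[
G \times_{H_P \cap L} (\ft^\circ + \fn_P \cap \fl) \longrightarrow G \times_{H_P} (\ft^\circ + \fn_P)
\]
is an isomorphism.
\end{lemma}

\begin{proof}
Write $N = N_P$ and $\fn = \fn_P$. Both varieties are smooth and irreducible, so it is enough to check that the map is bijective. This amounts to the bijectivity of $N \times_{N \cap L} (z + \fn \cap \fl) \to z + \fn$ for each $z \in \ft^\circ$. An element of $z + \fn$ is $N$-conjugate to one with semisimple part $z$, and the nilpotent part then lies in $\fn \cap \fl$. This gives surjectivity. Suppose that $u \in N$ takes one element of $z + \fn \cap \fl$ to another. After conjugating them by $N \cap L$ we may assume that both have semisimple part $z$. Then $u$ centralizes $z$, so $u \in N \cap L$. This gives injectivity.
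\end{proof}

\np
For $L = M$ we obtain the open embedding $\cU \subset T^*X_P$ mentioned in the introduction. From now on we regard all the spaces $C^P_\gamma$ as subspaces of $\CC[\cU]$.

\begin{lemma} \label{lem-C}
\begin{enumerate}
\item[(i)] The ring $C_0 := C^P_0$ is the normalization of $\mu^*\CC[\fg \times \ft]$. It does not depend on $P$, and $Y_P \to \Spec C_0$ is projective and birational.
\item[(ii)] $C_0^G = \CC[\ft]$, and every nonzero $G$-stable ideal of $C_0$ contains a nonzero element of $\CC[\ft]$.
\item[(iii)] $H^1(Y_P, \cL_\gamma)$ is a finitely generated $C_0$-module supported in codimension at least two. It is zero if $\gamma$ is $P$-dominant.
\item[(iv)] If $\Sigma \subset \Lambda$ is a finitely generated monoid of $P$-dominant weights, then $\oplus_{\gamma \in \Sigma}\, C^P_\gamma$ is a finitely generated algebra.
\end{enumerate}
\end{lemma}

\begin{proof}
On the open set $\cU/T = G/M \times \ft^\reg$ the map $\mu$ is injective and independent of $P$. Since $Y_P$ is normal and $\mu$ is projective, (i) follows.

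\np
An invariant function comes from $\CC[\ft^\reg]$ and has no pole along a wall, so $C_0^G = \CC[\ft]$. The zero set of a nonzero $G$-stable ideal meets $G/M \times \ft^\reg$ in the preimage of a proper closed subset of $\ft^\reg$. A nonzero polynomial vanishing on this subset and on the walls has a power in the ideal. This proves (ii).

\np
A proper birational morphism onto a normal variety is an isomorphism outside a subset of codimension at least two in the target. This gives the first part of (iii). The canonical bundle of $Y_P$ is trivial, and $\cL_\gamma$ is globally generated when $\gamma$ is $P$-dominant. The second part therefore follows from the relative Kawamata--Viehweg theorem, \cite[Theorem 1-2-3]{KMM}: if a smooth variety $Y$ is projective and birational over an affine variety and $\cL$ is relatively nef, then $H^i(Y, \omega_Y \otimes \cL) = 0$ for $i > 0$.

\np
Finally, let $\gamma_1, \dots, \gamma_r$ generate $\Sigma$. As the bundles $\cL_{\gamma_i}$ are globally generated, the total space of $\oplus_i \cL_{\gamma_i}^{-1}$ is proper over an affine variety. Its ring of functions is thus finitely generated, and this ring maps onto the algebra in (iv).
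\end{proof}

\begin{proposition} \label{prop-classical}
$C^Q_\gamma = c_{Q,P}(\gamma)\, C^P_\gamma$ for all $P, Q \in \cP$ and $\gamma \in \Lambda$.
\end{proposition}

\begin{proof}
A function $\varphi \in \CC[\cU]$ extends to $T^*X_P$ if and only if $w^P_\nu(\varphi) \geq 0$ for every primitive $\nu \in R_P$. So it suffices to prove, for such $\nu$ and every nonzero rational function $\varphi$ of weight $\gamma$, that
\begin{equation} \label{eq-wall}
w^P_\nu(\varphi) - w^Q_\nu(\varphi) =
\begin{cases} 0 & \text{if } \nu \in R_Q, \\ \gamma(h_\nu) & \text{if } \nu \notin R_Q. \end{cases}
\end{equation}
Apply Lemma \ref{lem-open} with $L = L_\nu$. The set $\ft^\circ$ contains the general point of $\ker \nu$. Over $\ft^\circ$ the variety $T^*X_P$ coincides with $G \times_L T^*(L/(H_P \cap L))$, compatibly with the embedding of $\cU$. If $\nu \in R_Q$, then $H_P \cap L = H_Q \cap L$ and \eqref{eq-wall} holds. Otherwise we restrict a general $G$-translate of $\varphi$ to the fiber over the base point of $G/L$, which changes neither order of vanishing. This reduces us to the case $G = L_\nu$, $P = P_\nu$, $Q = P_{-\nu}$.

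\np
For $\varphi \in C_0$, both $w^P_\nu(\varphi)$ and $w^Q_\nu(\varphi)$ equal the largest $n$ with $\varphi \in \nu^n C_0$. By Lemma \ref{lem-C} (i) the two valuations agree on all rational functions of weight zero. Hence the left side of \eqref{eq-wall} depends only on $\gamma$, and it does so additively. There are nonzero rational functions of every weight, so the left side equals $\langle \gamma, \kappa \rangle$ for a cocharacter $\kappa$ of $T$.

\np
Define a birational map $\Phi : T^*X_P \dashrightarrow T^*X_Q$ by
\[
\Phi(y) := y\, \kappa(\nu(y))^{-1}, \qquad y \in \cU .
\]
Then $w^P_\nu(\Phi^*\varphi) = w^Q_\nu(\varphi)$ for functions of a fixed weight. Both sides are $T$-invariant valuations, so the equality holds for all $\varphi$. Thus $\Phi$ identifies the local rings of the two divisors $\{\nu = 0\}$, and in particular it is defined at the general point of this divisor in $T^*X_P$. The map $\Phi$ commutes with $G$, with $T$, and with translations by the central subspace $\ker \nu$ of $\fg$. Under these actions the point $y_0 := [1, e_\nu]$ has a dense orbit in the divisor. Therefore $\Phi$ is defined at $y_0$.

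\np
Since $\Phi$ commutes with the maps to $\fg \times \ft$, we have $y_1 := \Phi(y_0) = [g, e']$ with $e' \in \fn_{-\nu}$ and $\Ad(g)e' = e_\nu$. The centralizer of $e'$ has dimension $\dim \fm$, so the $Q$-orbit of $e'$ is dense in $\fn_{-\nu}$. We may thus take $h_{-\nu} = \Ad(g)^{-1}h_\nu$. Let $\tau \mapsto \tau^h$ be the cocharacter of $P$ defined by $h_\nu$, and let $\bar h$ be its image in $T$. Writing $a \cdot y$ for dilation in the cotangent fibers, we obtain from Lemma \ref{lem-h}
\[
\tau^h y_0 = (\tau^2 \cdot y_0)\, \bar h(\tau), \qquad \tau^h y_1 = (\tau^2 \cdot y_1)\, \bar h(\tau)^{-1}.
\]
On the other hand $\Phi(a \cdot y) = (a \cdot \Phi(y))\, \kappa(a)^{-1}$. Applying $\Phi$ to the first equality gives $\tau^h y_1 = (\tau^2 \cdot y_1)\, \kappa(\tau)^{-2}\, \bar h(\tau)$. As $T$ acts freely, $\kappa = \bar h$, which is \eqref{eq-wall}.
\end{proof}

\section{Twisted differential operators} \label{sec-tw}

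\np
When $\ft \neq \fz(\fm)$, ordinary operators on $X_P$ will correspond to twisted operators on $X_Q$. We therefore fix $\xi \in \fz(\fm)$. Let $S$ be the ring of polynomial functions on the affine space $\xi + \ft$, and let $K$ be its field of fractions. Note that $\gr S = \CC[\ft]$.

\np
For $x \in \fg$ let $l_x$ and $r_x$ be the vector fields on $G$ given by the left and right regular representations. Let $\cN$ be the direct image on $G/P$ of
\[
\cD_G \Big/ \sum_{x \in \Lie H_P} \cD_G \big(r_x - (\xi - \rho_P, x)\big).
\]
The group $P$ acts on $\cN$ by right translations. For a finite dimensional $P$-module $E$ put $\cD(E) := \Hom_P(E, \cN)$. This sheaf is an exact contravariant functor of $E$, because $G \to G/P$ is a locally trivial $P$-bundle. Set
\[
\cD_\gamma := \cD(\CC_\gamma), \qquad D^P_\gamma := H^0(G/P, \cD_\gamma), \qquad D^P := \oplus_{\gamma \in \Lambda}\, D^P_\gamma .
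\]
The sheaf of algebras $\oplus_\gamma \cD_\gamma = \cN^{H_P}$ is the direct image of a sheaf of twisted differential operators on $X_P$. The sheaf $\gr \cD_\gamma$ is the direct image of $\cL_\gamma$. Hence $\gr D^P_\gamma \subset C^P_\gamma$ and $D^P$ is a domain. We have $D^P = D(X_P)$ if $\xi = \rho_P$. If $\ft = \fz(\fm)$, this holds for every $\xi$ and every $P$.

\np
The fields $l_x$ define a homomorphism $U(\fg) \to D^P_0$, and the commutator with $l_x$ is the derivative of the action of $G$. The fields $r_x$, $x \in \fp$, generate a central subalgebra of $\cD_0$. We identify it with $S$ by sending $r_x$ to the function $\lambda \mapsto (\lambda - \rho_P, x)$. Then
\begin{equation} \label{eq-shift}
s\, d = d\, s(\cdot + \gamma) \qquad \text{for } s \in S, \ d \in \cD_\gamma .
\end{equation}
By Lemma \ref{lem-C} (i), $D^P_0$ is a finitely generated $U(\fg) \otimes S$-module and its order filtration is a good filtration. By \eqref{eq-shift} the nonzero elements of $S$ may be inverted. We write $D^P \otimes K$ for the resulting $\Lambda$-graded domain, all such tensor products being over $S$.

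\np
Over an affine open subset $O$ of a translate of the big cell of $G/P$ we have
\begin{equation} \label{eq-local}
\cD_\gamma(O) = D(O) \otimes_\CC e^\gamma S,
\end{equation}
where $e^\gamma$ is an invertible function of weight $\gamma$ and $D(O)$ commutes with $e^\gamma$ and $S$. This is a free right $S$-module. For an irreducible $\pi \in S$ and $0 \neq d \in D^P_\gamma$, let $v^P_\pi(d)$ be the exponent of the highest power of $\pi$ dividing $d$ on the right in \eqref{eq-local}. It does not depend on $O$, since restriction to a smaller open set remains injective modulo $\pi$. We extend $v^P_\pi$ to $D^P_\gamma \otimes K$ in the obvious way.

\begin{lemma} \label{lem-val}
Let $d \in D^P_\gamma \otimes K$ and $d' \in D^P_\delta \otimes K$ be nonzero.
\begin{enumerate}
\item[(i)] $v^P_\pi(d) = 0$ for almost all $\pi$, and $d \in D^P_\gamma$ if and only if $v^P_\pi(d) \geq 0$ for all $\pi$.
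\item[(ii)] $v^P_\pi(dd') = v^P_{\pi'}(d) + v^P_\pi(d')$, where $\pi' = \pi(\cdot - \delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $S$ is factorial and the modules \eqref{eq-local} are free. Part (ii) follows from \eqref{eq-shift} and \eqref{eq-local}, since $D(O) \otimes_\CC S/\pi S$ is a domain.
\end{proof}

\np
The next lemma shows that the obstructions to lifting symbols live in codimension two.

\begin{lemma} \label{lem-lift}
\begin{enumerate}
\item[(i)] If $\gamma$ is $P$-dominant, then $\gr D^P_\gamma = C^P_\gamma$. In particular $\gr D^P_0 = C_0$.
\item[(ii)] For every $\gamma \in \Lambda$ and every irreducible $\pi \in \CC[\ft]$ there is $a \in C_0$ such that $w^P_\pi(a) = 0$ and $a\, C^P_\gamma \subset \gr D^P_\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Rees sheaf $\oplus_{k \geq 0}\, \cD_{\gamma, \leq k}\, \hbar^k$, and let $N$ be its first cohomology group. It is a nonnegatively graded right module over the Rees algebra of $D^P_0$. The long exact sequence of multiplication by $\hbar$ gives
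\[
C^P_\gamma / \gr D^P_\gamma \cong \ker(\hbar : N \to N), \qquad N/N\hbar \subset H^1(Y_P, \cL_\gamma).
\]
If $\gamma$ is $P$-dominant, then $N = N\hbar$ by Lemma \ref{lem-C} (iii). So $N = 0$, and (i) follows.

\np
In general $N/N\hbar$ is finitely generated, and hence so is $N$. The Rees algebra is Noetherian, so the $\hbar$-torsion submodule $N'$ of $N$ is killed by some power $\hbar^n$. By Lemma \ref{lem-C} (iii) there is a homogeneous element $a_0 \in C_0 \setminus \pi C_0$ which kills $H^1(Y_P, \cL_\gamma)$. Lift it to an element $\tilde a$ of the Rees algebra. Then $N \tilde a \subset N\hbar$, whence
\[
N' \tilde a^n \subset N' \cap N\hbar^n = N'\hbar^n = 0 .
\]
Thus $a = a_0^n$ has the required properties.
\end{proof}

\np
Left multiplication by the fields $l_x$ makes $\cD(E)$ a sheaf of $(U(\fg), \cD_0)$-bimodules. If $V$ is a finite dimensional $G$-module, multiplication by matrix coefficients gives an isomorphism of bimodules
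\begin{equation} \label{eq-tensor}
V^* \otimes_\CC \cD(E) \cong \cD(V \otimes E), \qquad v^* \otimes \phi \mapsto \big(v \otimes u \mapsto \langle v^*, gv \rangle\, \phi(u)\big),
\end{equation}
where $\fg$ acts diagonally on the left side. For $\eta \in \fh$ define $\omega_\eta \in S$ by
\[
\omega_\eta(\lambda) := |\lambda + \rho_\fm + \eta|^2 - |\rho|^2 .
\]
This polynomial does not depend on $P$.

\begin{lemma} \label{lem-cas}
\begin{enumerate}
\item[(i)] If $E$ is a simple $P$-module with highest weight $\eta$, then $\Omega$ acts on $\cD(E)$ as right multiplication by $\omega_\eta$.
\item[(ii)] The center of $U(\fg)$ maps to $S \subset D^P_0$ by a homomorphism which does not depend on $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a local section $\phi$ of $\cD(E)$, $u \in E$ and $x \in \fp$ we have $r_x \phi(u) = \phi(xu) + \phi(u) r_x$. Let $u$ be a highest weight vector; $\phi$ is determined by $\phi(u)$. Under left multiplication by the fields $r_x$, the element $\phi(u)$ is then a highest weight vector with the $S$-valued weight $\eta + \lambda - \rho_P$. A central element of $U(\fg)$, acting through the $r_x$, thus multiplies $\phi(u)$ on the right by its Harish-Chandra polynomial evaluated at $\lambda + \rho_\fm + \eta$. Finally, the operator on $G$ defined by a central element through the $l_x$ is the operator defined by its antipode through the $r_x$, and $\Omega$ is its own antipode. This proves (i), and the case $E = \CC$ gives (ii).
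\end{proof}

\section{The generic parameter} \label{sec-gen}

\np
In this section we show that the weight spaces of $D^P \otimes K$ do not depend on the positive system.

\begin{proposition} \label{prop-gen0}
The algebra $D^P_0 \otimes K$ is simple with center $K$. The homomorphism $U(\fg) \otimes_\CC K \to D^P_0 \otimes K$ is surjective, and its kernel does not depend on $P$.
\end{proposition}

\begin{proof}
Let $J \subset D^P_0$ be a $G$-stable $S$-submodule such that $\gr J$ contains a nonzero $G$-stable ideal of $C_0$. We claim that $D^P_0/J$ is a torsion $S$-module. Each isotypic component of $C_0$ is finitely generated over $C_0^G = \CC[\ft]$. So each isotypic component of $D^P_0/J$ is an $S$-module with a good filtration. By Lemma \ref{lem-C} (ii) its associated graded module is torsion. The component therefore has dimension less than $\dim \ft$, which proves the claim.

\np
The claim applies to any nonzero ideal of $D^P_0$, which gives simplicity. It also applies to the image of $U(\fg) \otimes S$, whose associated graded space contains the conductor of the normalization in Lemma \ref{lem-C} (i). This gives surjectivity. Central elements are $G$-invariant, and $(D^P_0)^G = S$ because $C_0^G = \CC[\ft]$. So the center is $K$.

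\np
The kernels $I_P$ and $I_Q$ are maximal ideals, and $I_P^G = I_Q^G$ by Lemma \ref{lem-cas} (ii). If they were distinct, we would have $1 \in I_P + I_Q$. Projecting onto the invariants would give $1 \in I_P^G + I_Q^G = I_P^G$, which is absurd.
\end{proof}

\np
We identify all the algebras $D^P_0 \otimes K$ with this quotient of $U(\fg) \otimes_\CC K$ and denote it by $A_K$. It is a Noetherian domain.

\begin{proposition} \label{prop-gen}
The $A_K$-bimodule $D^P_\gamma \otimes K$ is nonzero, and up to isomorphism it does not depend on $P$.
\end{proposition}

\begin{proof}
Let $V$ be the simple $G$-module with extremal weight $\gamma$. No weight of $V$ is longer than $\gamma$, and $\gamma \in \ft$. Hence $\gamma$ is the only weight of $V$ whose orthogonal projection to $\ft$ equals $\gamma$. It follows that $\CC_\gamma$ occurs exactly once as a composition factor of the $P$-module $V$, and that $\omega_\eta - \omega_\gamma$ is nonconstant for the highest weight $\eta$ of any other factor.

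\np
By Lemma \ref{lem-cas} (i) and the exactness of $\cD(\cdot)$, the $\omega_\gamma$-eigensheaf of $\Omega$ in $\cD(V) \otimes K$ is a direct summand isomorphic to $\cD_\gamma \otimes K$. Taking global sections and using \eqref{eq-tensor}, we get an isomorphism of $(U(\fg), A_K)$-bimodules
\[
D^P_\gamma \otimes K \cong \{\, u \in V^* \otimes_\CC A_K \mid \Omega u = u\, \omega_\gamma \,\}.
\]
The right side does not depend on $P$. The left action of $K$ is determined by the right one through \eqref{eq-shift}, and $U(\fg)$ and $K$ generate $A_K$. So the $A_K$-bimodule structure does not depend on $P$ either. Choosing $P$ for which $\gamma$ is dominant, we see that the bimodule is nonzero.
\end{proof}

\begin{lemma} \label{lem-rank}
Let $\gamma, \delta \in \Lambda$.
\begin{enumerate}
\item[(i)] For nonzero $d, d' \in D^P_\gamma \otimes K$ there are nonzero $a, a' \in D^P_0$ with $da = d'a'$.
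\item[(ii)] Multiplication $(D^P_\gamma \otimes K) \otimes_{A_K} (D^P_\delta \otimes K) \to D^P_{\gamma + \delta} \otimes K$ is bijective.
\item[(iii)] Every bimodule endomorphism of $D^P_\gamma \otimes K$ is right multiplication by an element of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), choose $0 \neq u \in D^P_{-\gamma}$, apply the Ore condition in $A_K$ to $ud$ and $ud'$, cancel $u$, and clear denominators. Next, the product of the components of weights $\gamma$ and $-\gamma$ is a nonzero ideal of $A_K$, hence equals $A_K$. Thus $D^P \otimes K$ is strongly graded. In a strongly graded ring the multiplication maps in (ii) are bijective and the components are invertible bimodules. Endomorphisms of an invertible bimodule are multiplications by central elements, which gives (iii).
\end{proof}

\section{Proofs of Theorems \ref{main1} and \ref{main2}} \label{sec-iso}

\np
It remains to pass from $K$ back to $S$. We begin with weight zero.

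\begin{lemma} \label{lem-zero}
The functions $v^P_\pi$ on $A_K$, the subring $A := D^P_0$ of $A_K$, and the symbol map $\sigma : A \to C_0$ do not depend on $P$.
\end{lemma}

\begin{proof}
Since $D^P_0$ and $D^Q_0$ are finitely generated over $U(\fg) \otimes S$, Proposition \ref{prop-gen0} provides a nonzero $s \in S$ with $sD^P_0 \subset D^Q_0$ and $sD^Q_0 \subset D^P_0$. Hence $v^P_\pi - v^Q_\pi$ is bounded on $A_K \setminus \{0\}$. By Lemma \ref{lem-val} (ii) its value at $a^n$ is $n$ times its value at $a$, so it vanishes. Lemma \ref{lem-val} (i) now gives $D^P_0 = D^Q_0$.

\np
The two order filtrations are good filtrations of the $U(\fg) \otimes S$-module $A$. So the two order functions differ by a bounded amount. They are additive on products, and therefore coincide. Comparing the two symbol maps, we obtain an automorphism of $C_0$ which fixes $\mu^*\CC[\fg \times \ft]$. By Lemma \ref{lem-C} (i) it is the identity.
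\end{proof}

\begin{proposition} \label{prop-weight}
Let $P, Q \in \cP$ and $\gamma \in \Lambda$.
\begin{enumerate}
\item[(i)] $\gr D^P_\gamma = C^P_\gamma$.
\item[(ii)] There is an isomorphism of $A$-bimodules $F_\gamma : D^P_\gamma \to D^Q_\gamma$ such that $\sigma(F_\gamma(d)) = c_{Q,P}(\gamma)\,\sigma(d)$ for all $d$. Every other bimodule isomorphism is a constant multiple of $F_\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F : D^P_\gamma \otimes K \to D^Q_\gamma \otimes K$ be an isomorphism given by Proposition \ref{prop-gen}. If $da = d'a'$ as in Lemma \ref{lem-rank} (i), then $F(d)a = F(d')a'$. Lemmas \ref{lem-val} (ii) and \ref{lem-zero} then show that
\[
n_\pi := v^Q_\pi(F(d)) - v^P_\pi(d)
\]
does not depend on $d \neq 0$. Almost all $n_\pi$ are zero. Multiplying $F$ on the right by $\prod_\pi \pi^{-n_\pi}$, we make all of them zero. By Lemma \ref{lem-val} (i), $F$ now maps $D^P_\gamma$ onto $D^Q_\gamma$. Any bimodule isomorphism $D^P_\gamma \to D^Q_\gamma$ preserves divisibility by powers of $\pi$. By Lemma \ref{lem-rank} (iii) it differs from $F$ by an element of $K$ without zeros or poles, that is, by a constant.

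\np
Taking symbols in the same two equalities, we see that the rational function $c := \sigma(F(d))/\sigma(d)$ on $\cU$ does not depend on $d$. It has weight zero. It is $G$-invariant, because a homomorphism of $U(\fg)$-bimodules commutes with the action of $G$. Thus $c \in \CC(\ft)$ and
\begin{equation} \label{eq-gr}
\gr D^Q_\gamma = c \cdot \gr D^P_\gamma .
\end{equation}

\np
To prove (i), choose $Q$ so that $\gamma$ is $Q$-dominant. Lemma \ref{lem-lift} (i), Proposition \ref{prop-classical} and \eqref{eq-gr} give $\gr D^P_\gamma = q\, C^P_\gamma$, where $q = c_{Q,P}(\gamma)/c \in \CC(\ft)$. Let $\pi \in \CC[\ft]$ be irreducible. By Lemma \ref{lem-lift} (ii), $w^P_\pi$ has the same minimum on $\gr D^P_\gamma$ as on $C^P_\gamma$. Hence $w^P_\pi(q) = 0$. As $\pi$ is arbitrary, $q$ is constant, and (i) follows.

\np
Now let $Q$ be arbitrary. By (i), \eqref{eq-gr} and Proposition \ref{prop-classical}, we have $c\, C^P_\gamma = c_{Q,P}(\gamma)\, C^P_\gamma$. Comparing the minima of the valuations once more, we find that $c/c_{Q,P}(\gamma)$ is constant. Rescaling $F$ gives (ii).
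\end{proof}

\begin{proposition} \label{prop-alg}
The map $F_{Q,P} := \oplus_\gamma F_\gamma : D^P \to D^Q$ is an isomorphism of algebras which is the identity on $A$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-zero} and uniqueness, $F_0$ is the identity. By Lemma \ref{lem-rank} (ii) and (iii), for $\gamma, \delta \in \Lambda$ there is a nonzero $k \in K$ such that
\[
F_\gamma(d)\, F_\delta(d') = F_{\gamma + \delta}(dd')\, k \qquad \text{for all } d \in D^P_\gamma, \ d' \in D^P_\delta .
\]
The maps $F_\gamma$ preserve all the functions $v_\pi$, so Lemma \ref{lem-val} (ii) shows that $k$ has no zeros or poles. Thus $k \in \CC^*$. Since $c_{Q,P}(\gamma + \delta) = c_{Q,P}(\gamma)\, c_{Q,P}(\delta)$, comparison of symbols gives $k = 1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main1}]
Take $\xi = \rho_P$. Part (i) is Proposition \ref{prop-weight} (i).

\np
For (ii) we use the standard description of horospherical embeddings, \cite[Sections 28, 29]{Ti}. The variety $Z$ has finitely many $G$-orbits. The union of $X_P$ with an orbit of codimension one has the form $G \times_P T'$. Here $T' \cong \CC \times (\CC^*)^{\dim T - 1}$ is the toric variety whose regular characters are the $\gamma \in \Lambda$ with $u(\gamma) \geq 0$, for a primitive element $u \in \Hom(\Lambda, \ZZ)$. Let $u_1, \dots, u_m$ be the elements obtained from all such orbits, regarded as linear functions on $\ft$. For $Z = X_P$ we have $m = 0$.

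\np
As $Z$ is normal, $D(Z)$ consists of the operators on $X_P$ which are regular along these orbits. In the coordinates \eqref{eq-local} this is a condition on the second factor only. An operator of weight $\gamma$ is regular along the $i$-th orbit if and only if it is divisible on the right by
\[
\prod_{0 \leq j < -u_i(\gamma)} \big(u_i(\lambda - \rho_P) - j\big) \in S .
\]
These polynomials are pairwise coprime, since the $u_i$ are distinct and primitive, and two opposite ones cannot both be negative on $\gamma$. Part (i) therefore gives
\[
\gr D(Z) = \bigoplus_{\gamma \in \Lambda} \Big( \prod_{i} u_i^{\max(0, -u_i(\gamma))} \Big)\, C^P_\gamma .
\]
The walls and the hyperplanes $\ker u_i$ cut $\ft_\RR$ into finitely many closed rational cones. Let $\Sigma$ be the monoid of points of $\Lambda$ in one of them. It is finitely generated and consists of $Q$-dominant weights for some $Q$. The exponents above are additive on $\Sigma$. By Proposition \ref{prop-classical}, the part of $\gr D(Z)$ with weights in $\Sigma$ is thus isomorphic to $\oplus_{\gamma \in \Sigma}\, C^Q_\gamma$, which is finitely generated by Lemma \ref{lem-C} (iv). Finitely many such subalgebras span $\gr D(Z)$.
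\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main2}]
Here $S = \CC[\ft]$ and $D^P = D(X_P)$ for every $P$. Propositions \ref{prop-weight} and \ref{prop-alg} provide an isomorphism satisfying (i) and (ii).

\np
Any isomorphism satisfying (i) preserves weights by \eqref{eq-shift}, and it is the identity on $A$ by Proposition \ref{prop-gen0}. By Proposition \ref{prop-weight} (ii) it equals $t(\gamma) F_\gamma$ in weight $\gamma$, with $t(\gamma) \in \CC^*$. Multiplicativity means that $t \in \Hom(\Lambda, \CC^*) = T$, and condition (ii) forces $t = 1$. Transitivity follows from this uniqueness, because $c_{Q',Q}\, c_{Q,P} = c_{Q',P}$ by Lemma \ref{lem-h}.

\np
Finally, $F_{Q,P}$ changes the order of an operator of weight $\gamma$ by $\deg c_{Q,P}(\gamma)$, which is additive in $\gamma$. The Poisson bracket of the symbols of operators of orders $i$ and $j$ is the class of their commutator in degree $i + j - 1$. So the induced map on symbols preserves brackets. By Theorem \ref{main1} (i) it is an isomorphism $\CC[T^*X_P] \to \CC[T^*X_Q]$.
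\end{proof}

\section{Proof of Theorem \ref{main3}} \label{sec-glue}

\np
Assume that $\ft = \fz(\fm)$. The ring $D$ contains $S = \CC[\ft]$ and all the commutative algebras $\CC[X_Q]$, $Q \in \cP$.

\begin{lemma} \label{lem-b}
Let $\gamma \in \Lambda$ be $Q$-dominant. The left ideal $D\,\CC[X_Q]_\gamma$ contains a polynomial $b \in S$ such that $b(\lambda) \neq 0$ whenever the real part of $\lambda$ is $Q$-dominant.
\end{lemma}

\begin{proof}
We work on $G/Q$. Let $V$ be the simple $G$-module containing a $Q$-eigenvector $v_\gamma$ of weight $\gamma$, and let $E := V^* \otimes \CC_\gamma$. Evaluation at $v_\gamma$ is a surjection of $Q$-modules $E \to \CC$. By \eqref{eq-tensor} it gives an embedding
\[
\iota : \cD_0 \longrightarrow \cD(E) = V \otimes_\CC \cD_\gamma, \qquad \iota(1) = \sum_i v_i \otimes f_i .
\]
Here $(v_i)$ is a basis of $V$, and the functions $f_i \in \CC[X_Q]_\gamma$ are defined by $g v_\gamma = \sum_i f_i(g) v_i$.

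\np
Let $\eta$ run over the highest weights of the composition factors of $\ker(E \to \CC)$, counted with multiplicity. By Lemma \ref{lem-cas} (i), the operator $\prod_\eta (\Omega - \omega_\eta)$ maps $\cD(E)$ into $\iota(\cD_0)$. It thus defines a homomorphism of sheaves of right $\cD_0$-modules $\Pi : V \otimes_\CC \cD_\gamma \to \cD_0$, and
\[
\Pi(\iota(1)) = b := \prod_\eta (\omega_0 - \omega_\eta).
\]
Locally $\cD_\gamma = e^\gamma \cD_0$, so every homomorphism of right modules $\cD_\gamma \to \cD_0$ is left multiplication by a global section of $\cD_{-\gamma}$. Hence $b = \sum_i d_i f_i$ with $d_i \in D^Q_{-\gamma}$.

\np
Each $\eta$ is a nonzero sum of positive roots and is dominant for $\fm$. If the real part of $\lambda \in \ft$ is $Q$-dominant, the number
\[
\omega_\eta(\lambda) - \omega_0(\lambda) = 2(\lambda, \eta) + 2(\rho_\fm, \eta) + |\eta|^2
\]
therefore has positive real part. So $b(\lambda) \neq 0$.
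\end{proof}

\begin{proposition} \label{prop-unit}
Let $J$ be a left ideal of $D$. Suppose that for each $Q \in \cP$ there is a $Q$-dominant $\gamma \in \Lambda$ with $\CC[X_Q]_\gamma \subset J$. Then $J = D$.
\end{proposition}

\begin{proof}
The closed chambers of $R$ cover $\ft_\RR$. By Lemma \ref{lem-b} the ideal $J \cap S$ has no zeros in $\ft$, so it contains $1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main3}]
{\bf (i)} Let $J$ be a nonzero two-sided ideal and let $Q \in \cP$. Since $X_Q$ is quasi-affine, an operator of positive order on $X_Q$ fails to commute with some regular function. Taking repeated commutators, we find that $J \cap \CC[X_Q] \neq 0$. This intersection is stable under $G$ and $T$, whose Lie algebras act by inner derivations. So it contains one of the simple modules $\CC[X_Q]_\gamma$. Proposition \ref{prop-unit} gives $J = D$.

\np
{\bf (ii)} Choose $\gamma \in \Lambda$ in the open chamber of $Q$. The sets $\{f \neq 0\}$ with $f \in \CC[X_Q]_\gamma$ are affine and cover $X_Q$. The sections of $\Loc_Q N$ over such a set are $N[f^{-1}]$. Hence $\Loc_Q$ is exact.

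\np
Suppose that $\Loc_Q N = 0$, and let $n \in N$. Each element of a basis of $\CC[X_Q]_\gamma$ has a power which kills $n$. So for large $k$ all products of $k$ basis elements kill $n$, and these products span the simple module $\CC[X_Q]_{k\gamma}$. If this happens for every $Q$, Proposition \ref{prop-unit} applies to the annihilator of $n$, and $n = 0$. Thus the exact functor $(\Loc_Q)_{Q \in \cP}$ is faithful. By the Barr--Beck theorem, an exact faithful functor between abelian categories which has a right adjoint is comonadic. This is the required equivalence.
\end{proof}

\np
The following example shows that Theorem \ref{main3} (i) does not extend to all $\Lambda$.

\begin{remark} \label{rem-segre}
Let $X_1 = \CC^2 \setminus \{0\}$ and let $X_2$ be the cone $\sum_{i=1}^8 x_i^2 = 0$ without its vertex. Their Segre product $X$, the punctured cone over the product of $\mathbb{P}^1$ and a six-dimensional quadric, is a space $X_P$ for $G = \mathrm{SL}_2 \times \mathrm{SO}_8$ and $\Lambda \cong \ZZ$. Write $\theta$ for the Euler operator on each of the three spaces. By \eqref{eq-local}, the \v{C}ech complexes of the sheaves $\cD_n$ consist of free right $\CC[\theta]$-modules. The K\"unneth formula therefore gives
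\[
D(X)_n = D(X_1)_n \otimes_{\CC[\theta]} D(X_2)_n .
\]
Consequently, if $N_1$ and $N_2$ are modules over $D(X_1)$ and $D(X_2)$ graded by the eigenvalues of $\theta$, then $N := \oplus_j\, N_{1,j} \otimes N_{2,j}$ is a $D(X)$-module.

\np
Take $N_1 = H^1(X_1, \mathcal{O})$, whose top degree is $-2$. By \cite{LSS}, $D(X_2)$ is generated by a Lie algebra $\mathfrak{so}_{10}$ spanned by the $x_i$, by $\mathfrak{so}_8$ and $\theta + 3$, and by the operators $y_i = x_i \sum_j \partial_j^2 - (2\theta + 6)\partial_i$. The rational function $(x_1 + \sqrt{-1}\, x_2)^{-2}$ is killed by all the $y_i$. So it generates a module $N_2$ whose bottom degree is $-2$. Then $N$ is nonzero and concentrated in a single degree. Its annihilator is a proper ideal containing $D(X)_1$, and $D(X)$ is not simple.
\end{remark}

\section{Highest weight varieties} \label{sec-hw}

\np
Let $G$ be semisimple and let $V_\gamma$ be the simple module with highest weight $\gamma \neq 0$. The closure $Z_\gamma \subset V_\gamma$ of the orbit of a highest weight vector is a normal cone of dimension at least two, obtained by adding the origin to the orbit, \cite{VP}. Levasseur and Stafford, \cite{LS2}, constructed operators of degree $-1$ on $Z_\gamma$ by way of the basic affine space. Formula \eqref{eq-c} determines the least order that such an operator can have.

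\np
Let $P$ be the stabilizer of the highest weight line. Let $h \in \fp$ be the semisimple element of an $\mathfrak{sl}_2$-triple through a point of the dense $P$-orbit in $\fn_P$.

\begin{proposition}
The ring $D(Z_\gamma)$ is finitely generated and Noetherian. For $k \geq 0$, the least order of a nonzero operator of degree $-k$ on $Z_\gamma$ is $k\gamma(h)$. The operators of degree $-k$ and order at most $k\gamma(h)$ form a $G$-module isomorphic to $V_{k\gamma}$, and the sum of these modules over all $k$ is a commutative subalgebra.
\end{proposition}

\begin{proof}
Take $\Lambda = \ZZ\gamma$ and $\xi = \rho_P$. Then $X_P = Z_\gamma \setminus \{0\}$ and $D(Z_\gamma) = D^P$, so the first assertion is a case of Theorem \ref{main1}. The set $\cP$ consists of $P$ and its opposite $Q$. There is a single primitive root $\nu \in R_P$, and we may take $h_\nu = h$. By Propositions \ref{prop-weight} and \ref{prop-alg}, the algebra isomorphism $F_{P,Q}$ maps $D^Q_{-k\gamma}$ onto $D^P_{-k\gamma}$ and raises orders by $k\gamma(h)$. The weight $-k\gamma$ is $Q$-dominant, and the elements of order zero in $D^Q_{-k\gamma}$ form the module $\CC[X_Q]_{-k\gamma} \cong V_{k\gamma}$. The subalgebra in the statement is the image of $\CC[X_Q]$.
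\end{proof}

\np
For a quadric cone $\gamma(h) = 2$, and we recover the operators $y_i$ of Remark \ref{rem-segre}. For the Pl\"ucker cone over the Grassmannian of $r$-planes in $\CC^n$, with $2r \leq n$, we get $\gamma(h) = r$. For the minimal nilpotent orbit in types D and E, the element $h$ is twice the coroot of the highest root, so $\gamma(h) = 4$. This agrees with the order of the operators found by Astashkevich and Brylinski, \cite{AB}.

\end{document}
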